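\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}

\begin{document}

\title{Hydrodynamic limit of the condensing zero range process\\ on randomly oriented graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the diffusive hydrodynamic limit of condensing zero range processes at all densities, including those above the critical one. The jump rate is any positive function with a finite positive limit at infinity. The limit is a one-phase Stefan problem in which the condensate plays the part of the latent heat. To our knowledge this was open even for simple symmetric jumps. We prove it in every dimension and, quenched, in non-reversible bistochastic random environments that satisfy a sector condition.

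Above the critical density the initial profile does not determine the limit by itself. We give a mild condition on the initial clusters under which it does, and show that the cluster size it allows is optimal in dimension three and higher. The main tool is a maximum principle for the potential generated by the particles, which takes the place of the two block estimate.
\end{abstract}

\section{Introduction}

Under diffusive scaling the density of a mean zero zero range process is expected to solve
\[
\partial_t\rho=\nabla\cdot\bigl(D\nabla\Phi(\rho)\bigr),
\]
where $\Phi(\rho)$ is the mean jump rate in equilibrium at density $\rho$. The entropy method \cite{gpv} and the relative entropy method \cite{yau} both prove this when there is a product equilibrium of every density, under growth conditions on the rates; see Kipnis and Landim \cite{kl}. For rates such as $g(k)=1+b/k$ with $b>2$, however, product equilibria exist only up to a finite critical density $\rho_c$. Any further mass gathers on a vanishing fraction of the vertices \cite{evans,jmp,gss}. This is \emph{condensation}. The equation is predicted to survive, with $\Phi$ constant on $[\rho_c,\infty)$ \cite{gss,sh}.

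Stamatakis \cite{stam} proved the prediction for smooth, strictly subcritical profiles, where no condensate is present. For general profiles Loulakis and Stamatakis \cite{ls} derived an equation for generalised Young measures. That equation does not identify the limit, for want of a two block estimate. We know of no proof of the prediction for supercritical profiles in any dimension.

Our starting point is the paper of Bal\'azs and Maxey-Hawkins \cite{bm}. They treat nondecreasing rates on a two-lane graph whose edges are randomly oriented in a bistochastic way, and they point to general divergence-free environments as a goal. In the present paper the process
\begin{itemize}
\item need not be attractive, and may condense,
\item may start above the critical density, with no assumption of local equilibrium,
\item lives in any dimension, in a bistochastic environment that may be non-reversible and non-gradient,
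\item has the predicted degenerate equation as its quenched hydrodynamic limit.
\end{itemize}
The graphs of \cite{bm} are a special case, and so are all irreducible translation invariant finite range jumps of mean zero.

The difficulty is not only technical. On a torus of side $N$, a vertex holding $N^2$ particles needs a macroscopic time to empty. Mass stored in this way is out of equilibrium with its surroundings, and the equation then fails (Proposition \ref{pr:sharp}). Since clusters do coarsen, one has to show that the dynamics does not concentrate the mass this far. Entropy bounds cannot show it, because every configuration with $O(N^d)$ particles has relative entropy $O(N^d)$.

We measure concentration by the potential of the particles with respect to the Green function of the reversed walk. A high maximum of this potential can only sit on a large cluster. A large cluster emits particles at the critical rate, and on average its surroundings cannot emit faster. So the maximum does not grow. To make this work in the presence of noise we follow the maximum backwards in time, which leads to a last passage problem that we solve by chaining. No reversibility is used. Once concentration is excluded, the proof ends with a monotonicity argument in $H^{-1}$.

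Several ingredients come from earlier work. The $H^{-1}$ method for reversible gradient systems appears in Chang and Yau \cite{cy}, Funaki and Spohn \cite{fs} and \cite[Chapter 5]{kl}. Test functions corrected by a resolvent were used by Gon\c calves and Jara \cite{gj} and Faggionato \cite{fag} for zero range processes among random conductances. The one block estimate for condensing rates is in \cite{stam,ls}; we include a short proof of the form we need. Other aspects of the dynamics of condensation are nucleation on a fixed graph \cite{bjl}, the metastable motion of the condensate \cite{agl}, and Euler hydrodynamics for attractive systems that condense through site disorder \cite{bmrs}.

Our environments include those with a bounded cycle representation, studied by Deuschel and K\"osters \cite{dk}, and uniformly elliptic ones with a bounded stream tensor. We do not cover unbounded stream tensors, which are allowed in the work of Kozma and T\'oth \cite{kt} and T\'oth \cite{toth} on a single walk. Nor do we cover rates without a finite limit.

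Section \ref{sc:2} contains the definitions and Section \ref{sc:3} the results, which are proved in Section \ref{sc:4}. The one block estimate is proved in Section \ref{sc:5}. Section \ref{sc:6} verifies our assumptions for random environments.

\section{Notation and definitions}\label{sc:2}

Let $\T_N^d=(\Z/N\Z)^d$, with $\ell^1$ distance $|x-y|$, and let $\T^d=(\mathbb R/\Z)^d$. For functions on $\T_N^d$ write $\la f,h\ra=\sum_xf(x)h(x)$ and $\|f\|^2=\la f,f\ra$. With $\Delta$ the nearest neighbour Laplacian, put $\|\nabla f\|^2=\la f,-\Delta f\ra$.

A configuration $\omega$ has $\omega_x\in\mathbb N_0$ particles at $x$, and $\delta_x$ is the configuration with one particle at $x$. Given rates $p_N(x,y)\ge0$, the process $\omega(s)$ has generator
\[
L_NF(\omega)=\sum_{x,y}p_N(x,y)\,g(\omega_x)\bigl(F(\omega-\delta_x+\delta_y)-F(\omega)\bigr).
\]
We assume
\[
\textbf{(R)}\qquad g(0)=0,\qquad g(k)>0\ \text{ for }k\ge1,\qquad \lim_{k\to\infty}g(k)=1 .
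\]
Any other finite positive limit reduces to this one by a time change. We write $g^*=\sup g$ and $u_x=g(\omega_x)$.

Let $g(k)!=g(1)\cdots g(k)$. The series $Z(\varphi)=\sum_k\varphi^k/g(k)!$ has radius of convergence $1$. When $Z(\varphi)<\infty$, let $\nu_\varphi$ be the product measure with marginals $\varphi^k/(Z(\varphi)g(k)!)$, and let $R(\varphi)=\nu_\varphi(\omega_0)$. Then
\begin{equation}\label{eq:ibp}
\nu_\varphi\bigl[g(\omega_x)F(\omega-\delta_x)\bigr]=\varphi\,\nu_\varphi[F].
\end{equation}
The critical density is $\rho_c=\lim_{\varphi\uparrow1}R(\varphi)\in(0,\infty]$. If it is finite, then $Z(1)<\infty$ and $R(1)=\rho_c$. Define $\Phi=R^{-1}$ on $[0,\rho_c)$ and $\Phi=1$ on $[\rho_c,\infty)$.

For $0<\varphi<1$ we have $\varphi R'(\varphi)=\operatorname{Var}(\omega_0)$, $\operatorname{Cov}(\omega_0,u_0)=\varphi$ and $\operatorname{Var}(u_0)\le g^*\varphi$. Cauchy--Schwarz gives $R'\ge1/g^*$, and therefore
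\begin{equation}\label{eq:mono}
(a-a')\bigl(\Phi(a)-\Phi(a')\bigr)\ge\bigl(\Phi(a)-\Phi(a')\bigr)^2/g^*,\qquad a,a'\ge0 .
\end{equation}

\textbf{The environment.} Let $Af(x)=\sum_yp_N(x,y)(f(y)-f(x))$ be the generator of one particle. We assume the following, with $C_0$ independent of $N$.
\begin{itemize}
\item[\textbf{(E1)}] $\sum_yp_N(x,y)=\sum_yp_N(y,x)\le C_0$, and $p_N(x,y)=0$ if $|x-y|>C_0$.
\item[\textbf{(E2)}] $\|\nabla f\|^2\le C_0\la f,-Af\ra$ and $|\la f,Ah\ra|\le C_0\|\nabla f\|\,\|\nabla h\|$ for all $f,h$.
\item[\textbf{(E3)}] There is a symmetric positive definite matrix $D$ such that, with $\cA=\nabla\cdot D\nabla$, every smooth $F$ on $\T^d$ satisfies
\[
N^{-d}\bigl\|(1-N^2A)^{-1}[F(\cdot/N)]-[(1-\cA)^{-1}F](\cdot/N)\bigr\|^2\to0 .
\]
\end{itemize}
By (E1) the measures $\nu_\varphi$ are stationary, and the adjoint of $A$ is the reversed generator $A^*f(x)=\sum_yp_N(y,x)(f(y)-f(x))$. Condition (E2) is ellipticity together with the sector condition. Condition (E3) is homogenisation for a single particle. For irreducible translation invariant jumps of finite range and mean zero, all three follow from the Fourier transform.

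Random examples are built as follows. Fix finitely many closed paths $c$ in $\Z^d$ that start at the origin; their steps need not be between nearest neighbours. Let $w_c(x)$, $x\in\Z^d$, be bounded real weights, jointly stationary and ergodic. Let $p(y,z)$ be the sum of $w_c(x)$ over all occurrences of the step $(y,z)$ in the translates $x+c$. Suppose that $p\ge0$, and that any two nearest neighbours are joined by a path of bounded length along which $p(y,z)+p(z,y)$ is bounded away from zero. Let $p_N$ be rates on $\T_N^d$ of the same form, with the same properties uniformly in $N$, whose weights agree with $w$ on $\{1,\dots,N\}^d$ except within a bounded distance of the boundary. We call this a \emph{cycle environment}.

\begin{lemma}\label{lm:env}
Almost every realisation of a cycle environment satisfies (E1)--(E3), with a deterministic matrix $D$.
\end{lemma}

This is standard homogenisation, recalled in Section \ref{sc:6}. Paths of length two give random conductances, and adding plaquettes gives bounded stream tensors. In the graphs of \cite{bm}, figure 1 is a directed $4$-cycle, and a figure 2 followed by a figure 3 is a union of two directed $4$-cycles. Numbering the vertices consecutively along the ladder gives a cycle environment with $d=1$. It is stationary under even shifts only, which makes no difference to the proof.

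\textbf{The limiting equation.} For $k\in\Z^d$ let $\lambda_k=4\pi^2k\cdot Dk$. For a finite signed measure $\mu$ on $\T^d$ put $\|\mu\|_{-1}^2=\sum_{k\ne0}|\hat\mu(k)|^2/\lambda_k$. Let $\rho_0$ be a nonnegative measure of mass $m$ with $\|\rho_0\|_{-1}<\infty$. Every bounded density qualifies, and so does every finite measure when $d=1$. The equation is
\begin{equation}\label{eq:pde}
\partial_t\rho=\cA\,\Phi(\rho),\qquad\rho|_{t=0}=\rho_0 ,
\end{equation}
and we use its usual $H^{-1}$ solution \cite{brezis}, obtained as follows.

Choose smooth $\Phi_\varepsilon$ with $\Phi_\varepsilon'>0$ and $|\Phi_\varepsilon-\Phi|\le\varepsilon$ on $[0,\infty)$. Let $\rho^\varepsilon\ge0$ be the classical solution with nonlinearity $\Phi_\varepsilon$, started from $\rho_0$ convolved with the heat kernel at time $\varepsilon$. By \eqref{eq:mono},
\[
\frac12\frac{\dd}{\dd t}\|\rho^\varepsilon-\rho^{\varepsilon'}\|_{-1}^2+\frac1{g^*}\int\bigl(\Phi(\rho^\varepsilon)-\Phi(\rho^{\varepsilon'})\bigr)^2\le2m(\varepsilon+\varepsilon').
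\]
So as $\varepsilon\to0$, $\rho^\varepsilon$ converges in $C([0,T];H^{-1})$ to a path of measures $\rho_t$, and $\Phi(\rho^\varepsilon)$ converges in $L^2([0,T]\times\T^d)$ to a function $\sigma$. We call $(\rho,\sigma)$ the solution of \eqref{eq:pde}.

If $\rho_0$ is bounded then so is $\rho$, and $\sigma=\Phi(\rho)$ by monotonicity. The same inequality shows that $\rho$ is then the only bounded weak solution. For $\rho_c<\infty$ this is a one-phase Stefan problem, with temperature $\sigma-1$ and latent heat $(\rho-\rho_c)_+$.

\textbf{Concentration.} For an integer $M\ge1$ let $\Gamma_M=(M^2N^{-2}-\Delta)^{-1}$ on $\T_N^d$, and define
\[
\mathcal C_M(\omega)=\min_{0\le\zeta\le\omega}\Bigl\{N^{-d}\sum_x(\omega_x-\zeta_x)+N^{-d-2}\la\zeta,\Gamma_M\zeta\ra\Bigr\},
\]
where $\zeta$ is real valued. This is nonincreasing in $M$. It is small if, after a small fraction of the mass is discarded, the rest has little Coulomb energy on scales below $N/M$. Our condition on the initial law is
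\[
\textbf{(I)}\qquad\lim_{M\to\infty}\limsup_{N\to\infty}\mathbb P\bigl(\mathcal C_M(\omega(0))>\beta\bigr)=0\quad\text{for every }\beta>0 .
\]
Finally, the empirical measures of the particles and of the rates are
\[
\pi^N_t=N^{-d}\sum_x\omega_x(tN^2)\,\delta_{x/N},\qquad\sigma^N_t=N^{-d}\sum_xu_x(tN^2)\,\delta_{x/N}.
\]

\section{Results}\label{sc:3}

\begin{theorem}\label{tm:1}
Let $d\ge1$ and assume (R) and (E1)--(E3). Suppose that $\pi_0^N\to\rho_0$ weakly in probability, where $\rho_0$ is a deterministic measure with $\|\rho_0\|_{-1}<\infty$, and that (I) holds. Let $(\rho,\sigma)$ be the solution of \eqref{eq:pde}. Then for every $T>0$ the following limits hold in probability.
\begin{enumerate}
\item[(i)] For every continuous $H$ on $\T^d$,
\[
\sup_{t\le T}\Bigl|\int H\,\dd\pi_t^N-\int H\,\dd\rho_t\Bigr|\to0 .
\]
\item[(ii)] For every continuous $\chi$ on $[0,T]\times\T^d$ and every bounded local function $\psi$,
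\[
\int_0^TN^{-d}\sum_x\chi(t,x/N)\,\psi\bigl(\tau_x\omega(tN^2)\bigr)\dd t\to\int_0^T\!\!\int_{\T^d}\chi(t,z)\,\nu_{\sigma(t,z)}(\psi)\,\dd z\,\dd t .
\]
\end{enumerate}
In particular both hold for almost every realisation of a cycle environment.
\end{theorem}

Suppose $\rho_0$ is bounded and take $\psi=\omega_0\ind\{\omega_0\le K\}$. Letting $N\to\infty$ and then $K\to\infty$, we see that the vertices with at most $K$ particles carry the density $\min(\rho,\rho_c)$. The condensate therefore has density exactly $(\rho-\rho_c)_+$.

\begin{remark}\label{rm:I}
Given that $\pi_0^N$ converges, (I) holds in each of the following cases.
\begin{enumerate}
\item[(a)] The dimension is $d=1$, with no further assumption.
\item[(b)] The occupation numbers are uniformly integrable:
\[
\lim_{K\to\infty}\limsup_{N\to\infty}N^{-d}\sum_x\E\bigl[\omega_x(0)\ind\{\omega_x(0)>K\}\bigr]=0 .
\]
\item[(c)] The $\omega_x(0)$ are independent with bounded means, and their variances are uniformly $o(N^2)$ if $d\ge3$, or $o(N^2/\log N)$ if $d=2$.
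\end{enumerate}
Indeed, the rows of $\Gamma_M$ sum to $N^2/M^2$. Its entries are at most $CN/M$, $C\log N$ and $C$ for $d=1$, $d=2$ and $d\ge3$ respectively. Take $\zeta=\omega$ in (a) and (c), and $\zeta=\min(\omega,K)$ in (b).
\end{remark}

Condition (I) cannot be dropped, and the order $o(N^2)$ in (c) cannot be relaxed to $O(N^2)$.

\begin{proposition}\label{pr:sharp}
Let $d\ge3$, assume (R), and take simple symmetric jumps. Let $\rho_0$ be smooth and nonconstant, with $0<\rho_0<\rho_c$. Let the $\omega_x(0)$ be independent, equal to $N^2$ with probability $\rho_0(x/N)/N^2$ and to $0$ otherwise. Then $\pi_0^N\to\rho_0$ in probability, but for all small $t>0$ the measure $\pi^N_t$ does not converge in probability to $\rho_t$.
\end{proposition}

\section{The potential method}\label{sc:4}

\subsection{Outline of proof}

It is enough to treat deterministic initial configurations, along an arbitrary subsequence of $N$. Indeed, $\pi_0^N$ and the sequence $(\mathcal C_M(\omega(0))\wedge1)_{M\ge1}$ converge jointly in law along subsequences. By Skorokhod's representation we may take the convergence to be almost sure, and then condition on $\omega(0)$. So from now on $\omega(0)$ is deterministic,
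\[
\pi_0^N\to\rho_0,\qquad\lim_{M\to\infty}\limsup_{N\to\infty}\mathcal C_M(\omega(0))=0 ,
\]
and the number of particles is at most $CN^d$. The constant $C$ may change from line to line. It depends on $g,d,C_0,m,T$, but not on $N$, $M$ or the small parameters $\alpha,\beta,\varepsilon$. Microscopic time is denoted by $s$ and macroscopic time by $t$.

Section \ref{sc:4.2} introduces the potential and shows that large scale averages of the jump rate do not exceed $1$. Section \ref{sc:4.3} proves the maximum principle. In Section \ref{sc:4.4} we deduce that (I) persists in time, and use this for two replacements. One homogenises the linear equation that relates $\pi^N$ to $\sigma^N$. The other identifies the product of these two measures. Section \ref{sc:4.5} combines them to bound the $H^{-1}$ distance to $\rho^\varepsilon$.

\subsection{Bounding the potential: initial steps}\label{sc:4.2}

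Fix $M$, let $N>2M$, and put
\[
r=N/M,\qquad\Gamma=\Gamma_M,\qquad G=(r^{-2}-A^*)^{-1},\qquad P=r^{-2}G .
\]
The matrix $P$ is doubly stochastic, and $GA^*=A^*G=P-I$.

\begin{lemma}\label{lm:green}
\begin{enumerate}
\item[(i)] $C^{-1}\la h,\Gamma h\ra\le\la h,Gh\ra\le C\la h,\Gamma h\ra$ for every $h$.
\item[(ii)] If $d\ge2$, then $\|\nabla(G(x,\cdot)-G(x',\cdot))\|^2\le C|x-x'|^{1/2}$ and $\|\nabla G(x,\cdot)\|^2\le CN^{1/2}$.
\item[(iii)] $|G(x,y)-G(x,y')|\le C$ whenever $|y-y'|\le C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $[f]^2=r^{-2}\|f\|^2+\|\nabla f\|^2$, so that $[\Gamma h]^2=\la h,\Gamma h\ra$. By (E2),
\[
[Gh]^2\le C\la h,Gh\ra\le C[\Gamma h]\,[Gh],\qquad[\Gamma h]^2=\la\Gamma h,(r^{-2}-A^*)Gh\ra\le C[\Gamma h]\,[Gh].
\]
These give (i).

The function $f=G(x,\cdot)-G(x',\cdot)$ solves $(r^{-2}-A)f=\delta_x-\delta_{x'}$, so $\|\nabla f\|^2\le C(f(x)-f(x'))$. For $d\ge2$ the effective resistance between distinct points $x,x'$ of $\T_N^d$ is at most $C\log(1+|x-x'|)$. Hence $|f(x)-f(x')|\le C|x-x'|^{1/4}\|\nabla f\|$, which proves the first bound in (ii). The second follows by averaging over $x'$, because $\sum_{x'}G(x',\cdot)$ is constant.

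For (iii) let $y\neq y'$ and $h=G(\cdot,y)-G(\cdot,y')$, so that $(r^{-2}-A^*)h=\delta_y-\delta_{y'}$. As before $\|\nabla h\|^2\le C(h(y)-h(y'))\le C\|\nabla h\|$, whence $h(y)-h(y')\le C$. A positive maximum of $h$ can only be attained at $y$, and a negative minimum only at $y'$. Since $\sum_xh(x)=0$, it follows that $|h|\le C$.
\end{proof}

For a deterministic function $f$, the process
\[
\cM_s(f)=\la f,\omega(s)-\omega(0)\ra-\int_0^s\la Af,u(s')\ra\,\dd s'
\]
is a martingale. Its predictable quadratic variation grows at rate at most $C\|\nabla f\|^2$. Now let $f_s$ be deterministic and piecewise constant in time, with $|f_s(y)-f_s(y')|\le C$ for $|y-y'|\le C_0$. The exponential formula for jump processes shows that for $|\theta|\le1$
\begin{equation}\label{eq:exp}
\exp\Bigl(\theta\int_0^s\dd\cM_{s'}(f_{s'})-C\theta^2\int_0^s\|\nabla f_{s'}\|^2\dd s'\Bigr)\quad\text{is a supermartingale.}
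\end{equation}
Writing $\cM_s(x)=\cM_s(G(x,\cdot))$, the potential $G\omega$ evolves by
\begin{equation}\label{eq:evol}
\dd(G\omega(s))(x)=\bigl((Pu(s))(x)-u_x(s)\bigr)\dd s+\dd\cM_s(x).
\end{equation}

We next state the one block estimate. Let $\nu=\nu_{1/2}$, and let $f^N_s$ be the density of the law of $\omega(s)$ with respect to $\nu$. Put
\[
\cD_{xy}(s)=\nu\Bigl[\Bigl(\sqrt{f^N_s(\omega+\delta_x)}-\sqrt{f^N_s(\omega+\delta_y)}\Bigr)^2\Bigr].
\]
By \eqref{eq:ibp} and Cauchy--Schwarz, at time $s$ every function $F$ satisfies
\begin{equation}\label{eq:cs}
\bigl|\E[u_xF(\omega-\delta_x)-u_yF(\omega-\delta_y)]\bigr|^2\le\cD_{xy}(s)\,\E\bigl[u_xF(\omega-\delta_x)^2+u_yF(\omega-\delta_y)^2\bigr].
\end{equation}
Extend configurations periodically to $\Z^d$, and define a measure $\Theta_N$ on $[0,T]\times\T^d\times\mathbb N_0^{\Z^d}$ by
\[
\int F\,\dd\Theta_N=\E\int_0^TN^{-d}\sum_xF\bigl(t,x/N,\tau_x\omega(tN^2)\bigr)\dd t .
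\]

\begin{lemma}[One block estimate]\label{lm:one}
For every $T>0$ the following hold.
\begin{enumerate}
\item[(i)] $\int_0^{TN^2}\sum_{|x-y|=1}\cD_{xy}(s)\,\dd s\le CN^d$.
\item[(ii)] The measures $\Theta_N$ are tight. Every limit point has the form $\dd t\,\dd z\int Y_{t,z}(\dd\varphi)\,\nu_\varphi$, where the $Y_{t,z}$ are probability measures on $\{\varphi\in[0,1]:Z(\varphi)<\infty,\ R(\varphi)<\infty\}$.
\end{enumerate}
\end{lemma}

This is proved in Section \ref{sc:5}. Its first consequence is that the system cannot be supersaturated on large scales.

\begin{lemma}\label{lm:super}
For fixed $M$ and $T$,
\[
\E\int_0^{TN^2}\bigl(\max_x(Pu(s))(x)-1\bigr)_+\dd s=o(N^2).
\]
\end{lemma}

\begin{proof}
Fix $\theta>0$. In $P=\int_0^\infty r^{-2}e^{-s/r^2}e^{sA^*}\dd s$, the times $s\le\theta r^2$ contribute at most $\theta g^*$ to $(Pu)(x)$. The remaining times contribute $\la f,u\ra$, where
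\[
f=e^{-\theta}r^{-2}(r^{-2}-A)^{-1}q,\qquad q=e^{\theta r^2A}\delta_x .
\]
Here $f\ge0$ and $\sum_yf(y)\le1$. Nash's inequality and (E2) give $\|q\|^2\le N^{-d}+C(\theta r^2)^{-d/2}$. Testing the equation for $f$ against $f$ gives $\|f\|\le\|q\|$ and $\|\nabla f\|\le Cr^{-1}\|q\|$.

Let $u^\ell_y$ be the average of $u$ over $y+\{0,\dots,\ell-1\}^d$. Then $|\la f,u-u^\ell\ra|\le C\ell\|\nabla f\|N^{d/2}$. So, with a constant $C'$ that depends on $\theta$ and $M$,
\[
\max_x(Pu)(x)\le1+\theta g^*+\frac{C'\ell}N+C'\Bigl(N^{-d}\sum_y(u_y^\ell-1)_+^2\Bigr)^{1/2}.
\]
Under $\nu_\varphi$ the mean of $u_0^\ell$ is $\varphi\le1$ and its variance is at most $C\ell^{-d}$. Lemma \ref{lm:one}(ii) therefore gives $\limsup_N\int(u_0^\ell-1)_+^2\,\dd\Theta_N\le C\ell^{-d}$. Let $N\to\infty$, then $\ell\to\infty$, then $\theta\to0$.
\end{proof}

\subsection{The maximum principle}\label{sc:4.3}

In this subsection $d\ge2$. Let $n$ be the least power of two with $n\ge TN^2$. A \emph{path} is any map $\gamma:\{1,\dots,n\}\to\T_N^d$. Its length and the noise it collects are
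\[
|\gamma|=\sum_{s=1}^{n-1}|\gamma(s+1)-\gamma(s)|,\qquad X(\gamma)=\sum_{s=1}^n\bigl(\cM_s(\gamma(s))-\cM_{s-1}(\gamma(s))\bigr).
\]
Construct the process by thinning independent Poisson clocks of rate $g^*p_N(y,x)$ on the oriented edges. Let $a_s(x)$ count the rings during $(s-1,s]$ on the edges that point into $x$. For integer $s$ these are independent Poisson variables with bounded means.

\begin{lemma}\label{lm:path}
For every $\alpha\in(0,1)$ there is $B$, independent of $M$, with the following property. For large $N$, outside an event of probability $\exp(-N^{1/5})$, we have $\sup_{s\le n}\max_x|\cM_s(x)|\le\alpha N^2$, and every path satisfies
\[
X(\gamma)\le C\alpha N^2+B|\gamma|,\qquad\sum_{s=1}^na_s(\gamma(s))\le C(N^2+|\gamma|).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Apply \eqref{eq:exp} with $\theta=\pm1/N$ and Lemma \ref{lm:green}(ii), (iii). By Doob's inequality the bound on $\cM_s(x)$ fails with probability at most $2N^d\exp(-\alpha N+CN^{1/2})$.

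\textbf{Step 2.} By the exponential Chebyshev inequality, the probability that some path has $\sum_sa_s(\gamma(s))>C_1(n+|\gamma|)$ is at most
\[
N^d\Bigl(e^{C-C_1}\sum_{v\in\Z^d}e^{-C_1|v|}\Bigr)^n .
\]
This is at most $N^de^{-n}$ for a large constant $C_1$.

\textbf{Step 3.} We bound $X$ by chaining. For $0\le i\le\log_2n$ let $\gamma_i(s)=\gamma(2^i\lceil s2^{-i}\rceil)$. Then $\gamma_0=\gamma$. The last $\gamma_i$ is constant, so Step 1 bounds its noise by $\alpha N^2$.

Fix $i<\log_2n$. Put $z_j=\gamma(j2^i)$ for $1\le j\le n2^{-i}$, and $v_j=|z_{j+1}-z_j|$, so that $\sum_jv_j\le|\gamma|$. The difference $X(\gamma_i)-X(\gamma_{i+1})$ depends on $\gamma$ only through $(z_j)$. It is the integral $\int\dd\cM_s(f_s)$, where $f_s=G(z_j,\cdot)-G(z_{j+1},\cdot)$ on the $j$th time interval of length $2^i$ if $j$ is odd, and $f_s=0$ if $j$ is even. For fixed $(z_j)$, \eqref{eq:exp} and Lemma \ref{lm:green} give, for $0<\theta\le1$,
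\[
\log\E\exp\Bigl(\theta2^{-3i/4}\bigl(X(\gamma_i)-X(\gamma_{i+1})\bigr)\Bigr)\le C\theta^2\sum_j(2^{-i}v_j)^{1/2}\le C\theta^2\sum_j\bigl(1+2^{-7i/8}v_j\bigr).
\]
Fix $\theta$ so that $C\theta\le\alpha/4$ here, and let $B_0\ge1$. Summing over $(z_j)$, the probability that
\begin{equation}\label{eq:bad}
X(\gamma_i)-X(\gamma_{i+1})>2^{-i/8}\Bigl(\alpha n+B_0\sum_jv_j\Bigr)\quad\text{for some path}
\end{equation}
is at most
\[
N^d\Bigl[\exp\bigl(-\tfrac34\theta\alpha2^{i/8}\bigr)\sum_{v\in\Z^d}\exp\bigl(-\tfrac12\theta B_02^{-7i/8}|v|\bigr)\Bigr]^{n2^{-i}}.
\]
Since $\log(1+y)\le7y^{1/7}$, the logarithm of the sum over $v$ is at most
\[
d\log\Bigl(1+\frac{4\cdot2^{7i/8}}{\theta B_0}\Bigr)\le7d\Bigl(\frac4{\theta B_0}\Bigr)^{1/7}2^{i/8}.
\]
Choose $B_0$ so large that this is at most $\frac14\theta\alpha2^{i/8}$; the choice does not depend on $i$. Then \eqref{eq:bad} has probability at most $N^d\exp(-\frac12\theta\alpha n^{1/8})$.

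If \eqref{eq:bad} occurs for no $i$, then $X(\gamma)\le\alpha N^2+13(\alpha n+B_0|\gamma|)$ for every path, because $\sum_i2^{-i/8}<13$. As $n$ is of order $N^2$, the lemma follows.
\end{proof}

\begin{proposition}[Maximum principle]\label{pr:max}
Let $d\ge2$. For every $\alpha\in(0,1)$ there is $K_1$, independent of $M$, with the following property. Let $\omega''\ge0$ be any deterministic function on $\T_N^d$, and let $W_s=G(\omega(s)-\omega'')$. Then
\[
\sup_{s\le TN^2}\max_xW_s(x)\le\max\bigl\{\max_xW_0(x),\,K_1r^2\bigr\}+\alpha N^2+\Xi_N ,
\]
where $\Xi_N\ge0$ and $\E\,\Xi_N=o(N^2)$ for fixed $M$.
\end{proposition}

\begin{proof}
It suffices to prove the bound with $C\alpha$ in place of $\alpha$. We always have $W_s\le CN^{d+2}$, so the exceptional event of Lemma \ref{lm:path} can be absorbed in $\Xi_N$. We work outside that event.

Choose $K\ge1/\alpha$ such that $g(k)\ge1-\alpha$ for all $k\ge K/2$. The constant $K_1>K$ is chosen at the end. Write
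\[
b=\max\{\max_xW_0(x),K_1r^2\},\qquad B'=(K_1-K)/C_0^2 .
\]

\textbf{Step 1.} Suppose that $W_s(y)>b$ and $\omega_y(s)\le K$. Then
\[
A^*W_s(y)=r^{-2}W_s(y)-\omega_y(s)+\omega''_y\ge K_1-K .
\]
By (E1), some $y'$ within distance $C_0$ of $y$ has $W_s(y')\ge W_s(y)+(K_1-K)/C_0$. We repeat this as long as possible. The procedure ends, since $W_s$ increases strictly. Thus from any $y$ with $W_s(y)>b$ we reach a vertex $y^*$ with
\begin{equation}\label{eq:hop}
\omega_{y^*}(s)>K,\qquad W_s(y^*)\ge W_s(y)+B'|y^*-y| .
\end{equation}

\textbf{Step 2.} Let $S\le n$ be an integer, and suppose that $W_S(x)>b$. We build a path backwards in time. Let $\gamma(S)$ be the vertex that Step 1 produces from $x$ at time $S$. Given $\gamma(s+1)$, stop and set $S_0=s$ if $W_s(\gamma(s+1))\le b$. Otherwise let $\gamma(s)$ be the vertex that Step 1 produces from $\gamma(s+1)$ at time $s$. We stop at time $0$ at the latest.

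Extend $\gamma$ to $\{1,\dots,n\}$ by constants at both ends. Telescoping and \eqref{eq:hop} give
\begin{equation}\label{eq:tele}
W_S(x)\le b+\sum_{s=S_0+1}^S\bigl(W_s(\gamma(s))-W_{s-1}(\gamma(s))\bigr)-B'|\gamma| .
\end{equation}

\textbf{Step 3.} For $S_0<s\le S$ the vertex $\gamma(s)$ holds more than $K$ particles at time $s$. Either it held at least $K/2$ particles throughout $[s-1,s]$, or $a_s(\gamma(s))>K/2$. In both cases
\[
\int_{s-1}^s\bigl(1-u_{\gamma(s)}(s')\bigr)\dd s'\le\alpha+\frac2Ka_s(\gamma(s)).
\]
The martingale increments in \eqref{eq:tele} add up to $X(\gamma)$ with an error of at most $3\alpha N^2$, which comes from the two extensions. So \eqref{eq:evol} and Lemma \ref{lm:path} yield
\[
W_S(x)\le b+\int_0^n\bigl(\max_y(Pu(s))(y)-1\bigr)_+\dd s+C\alpha N^2+(C+B-B')|\gamma| .
\]
Choose $K_1$ so that $B'\ge C+B$. The integral has expectation $o(N^2)$ by Lemma \ref{lm:super}. Finally, by \eqref{eq:evol}, $W_s(x)$ increases by at most $g^*+2\alpha N^2$ between consecutive integer times.
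\end{proof}

\subsection{Replacements}\label{sc:4.4}

We return to general $d\ge1$. The next proposition says that the dynamics preserves condition (I).

\begin{proposition}\label{pr:prop}
Let $\beta\in(0,1)$. For all sufficiently large $M$ there are deterministic sets $O=O_N\subset\T_N^d$ such that, with $h(s)=\omega(s)\ind_{O^c}$,
\[
\limsup_{N\to\infty}\E\sup_{s\le TN^2}\Bigl\{N^{-d}\sum_{x\in O}\omega_x(s)+N^{-d-2}\la h(s),\Gamma_Mh(s)\ra\Bigr\}\le C\beta .
\]
\end{proposition}

\begin{proof}
If $d=1$, take $O=\emptyset$ and use $\Gamma_M(x,y)\le CN/M$. Let $d\ge2$, and take $K_1$ from Proposition \ref{pr:max} with $\alpha=\beta$. Let $M$ be so large that $K_1/M^2\le\beta$ and $\mathcal C_M(\omega(0))\le\beta^2$ for large $N$.

Let $\zeta$ attain the minimum in $\mathcal C_M(\omega(0))$. Lemma \ref{lm:green}(i) gives $\la\zeta,G\zeta\ra\le C\beta^2N^{d+2}$. Put
\[
\omega'=\zeta\,\ind\{G\zeta\le\beta N^2\},\qquad\omega''=\omega(0)-\omega' .
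\]
By Markov's inequality $\sum_x\omega''_x\le C\beta N^d$. A positive maximum of $G\omega'$ can only be attained where $\omega'>0$, so $G\omega'\le\beta N^2$ everywhere. Proposition \ref{pr:max} now gives
\begin{equation}\label{eq:dom}
G\omega(s)\le G\omega''+2\beta N^2+\Xi_N,\qquad s\le TN^2 .
\end{equation}
Let $O=\{G\omega''>\beta N^2\}$. By Lemma \ref{lm:green}(i) and \eqref{eq:dom},
\[
\la h,\Gamma h\ra\le C\la h,G\omega\ra\le CN^d(3\beta N^2+\Xi_N).
\]

It remains to bound the mass on $O$. Let $q(x)$ be the probability that the walk with generator $A$, started at $x$ and killed at rate $r^{-2}$, visits $O$. The function $e=(r^{-2}-A)q$ is nonnegative and supported on $O$, and $\la q,f\ra=\la e,Gf\ra$ for every $f$. Using \eqref{eq:dom} and the definition of $O$,
\[
\sum_{x\in O}\omega_x(s)\le\la e,G\omega(s)\ra\le\Bigl(3+\frac{\Xi_N}{\beta N^2}\Bigr)\la e,G\omega''\ra\le\Bigl(3+\frac{\Xi_N}{\beta N^2}\Bigr)\sum_x\omega''_x .
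\]
Take expectations.
\end{proof}

\begin{lemma}\label{lm:lin}
For every $k\in\Z^d$,
\[
\lim_{N\to\infty}\E\sup_{t\le T}\Bigl|\hat\pi^N_t(k)-\hat\pi_0^N(k)+\lambda_k\int_0^t\hat\sigma^N_{t'}(k)\,\dd t'\Bigr|=0 .
\]
\end{lemma}

\begin{proof}
Let $H(x)$ be $\cos(2\pi k\cdot x/N)$ or $\sin(2\pi k\cdot x/N)$. Put $H_N=(1+\lambda_k)(1-N^2A)^{-1}H$ and $f=H_N-H$. In this proof constants may depend on $k$. We have $|f|\le C$. By (E2), $\|\nabla H_N\|^2+\|\nabla f\|^2\le CN^{d-2}$, and by (E3), $\|f\|^2=o(N^d)$.

The martingale $N^{-d}\cM_{tN^2}(H_N)$ has variance $O(N^{-d})$. Moreover $N^2AH_N=-\lambda_kH+f$, and $N^{-d}\la f,u\ra\to0$ uniformly because $u$ is bounded. It remains to show that $N^{-d}\E\sup_s|\la f,\omega(s)\ra|\to0$. With $O$ and $h$ from Proposition \ref{pr:prop},
\[
|\la f,\omega\ra|\le C\sum_{x\in O}\omega_x+\la h,\Gamma h\ra^{1/2}\bigl(r^{-2}\|f\|^2+\|\nabla f\|^2\bigr)^{1/2}.
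\]
So the upper limit is at most $C\sqrt\beta$, and $\beta$ is arbitrary.
\end{proof}

Let $\cK_M$ be convolution with the Fej\'er kernel, that is, the Fourier multiplier
\[
\kappa_M(k)=\prod_{i=1}^d(1-|k_i|/M)_+ .
\]
We use the same symbol on $\T^d$ and on $\T_N^d$. On both spaces it is a symmetric probability kernel. The next lemma is our substitute for the two block estimate.

\begin{lemma}\label{lm:prod}
For every $t\le T$,
\[
\limsup_{M\to\infty}\limsup_{N\to\infty}N^{-d-2}\,\E\int_0^{tN^2}\Bigl(\sum_x(\omega_x-1)u_x-\la\omega,\cK_Mu\ra\Bigr)\dd s\le0 .
\]
\end{lemma}

\begin{proof}
Take $\beta,M,O,h$ as in Proposition \ref{pr:prop}. Let $\mu_k\asymp|k|^2/N^2$ be the eigenvalues of $-\Delta$ on $\T_N^d$. Let $\Gamma'$ be the multiplier $(1-\kappa_M(k))/\mu_k$, with value $0$ at $k=0$. Then $-\Delta\Gamma'=I-\cK_M$.

Put $V(\omega)=\Gamma'(\omega\ind_{O^c})$ and $F_{xy}=V_x-V_y$. Since $(1-\kappa_M(k))^2\le C\min(1,r^2\mu_k)$, we have $\|\nabla V\|^2\le C\la h,\Gamma h\ra$. Summing over unoriented nearest neighbour edges, define
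\[
J=\sum_{\{x,y\}}\bigl(u_xF_{xy}(\omega-\delta_x)-u_yF_{xy}(\omega-\delta_y)\bigr)=\sum_xu_x\,(-\Delta V)_x(\omega-\delta_x).
\]
Now $(-\Delta V)_x(\omega-\delta_x)=h_x-(\cK_Mh)_x-\ind_{O^c}(x)(1-\cK_M(x,x))$. As $\cK_M\ge0$ and $h\le\omega$, this gives
\[
\sum_x(\omega_x-1)u_x-\la\omega,\cK_Mu\ra\le J+g^*\sum_{x\in O}\omega_x .
\]
Removing a particle from $x$ or $y$ changes $F_{xy}$ by at most $\Gamma'(x,x)-\Gamma'(x,y)=(1-\cK_M(x,x))/(2d)\le1$. Hence \eqref{eq:cs}, Cauchy--Schwarz and Lemma \ref{lm:one}(i) give
\[
\int_0^{tN^2}\E J\,\dd s\le CN^{d/2}\Bigl(\int_0^{TN^2}\bigl(\E\la h,\Gamma h\ra+N^d\bigr)\dd s\Bigr)^{1/2}\le\bigl(C\sqrt\beta+o(1)\bigr)N^{d+2}.
\]
So for all large $M$ the inner upper limit in the lemma is at most $C\sqrt\beta$.
\end{proof}

\subsection{Proof of Theorem \ref{tm:1}}\label{sc:4.5}

\begin{proof}[Proof of Theorem \ref{tm:1}]
Pass to a subsequence along which $\Theta_N$ converges, and let $Y$ be as in Lemma \ref{lm:one}. Fix $t\le T$ and $\varepsilon>0$. For measures on $\T^d$ put
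\[
\|\mu\|_{(M)}^2=\sum_{k\ne0}\kappa_M(k)|\hat\mu(k)|^2/\lambda_k .
\]
This is a finite sum, and it increases to $\|\mu\|_{-1}^2$ as $M\to\infty$.

\textbf{Step 1.} Apply Lemma \ref{lm:lin} and the equation for $\rho^\varepsilon$ to each of the finitely many modes. All Fourier coefficients involved are bounded, and the total masses of $\pi^N$ and $\rho^\varepsilon$ differ by $o(1)$. So, as $N\to\infty$,
\begin{equation}\label{eq:energy}
\E\|\pi_t^N-\rho_t^\varepsilon\|_{(M)}^2+2\,\E\int_0^tI_{t'}\,\dd t'=\|\rho_0-\rho_0^\varepsilon\|^2_{(M)}+o(1),
\end{equation}
where
\[
I_t=\int_{\T^d}\cK_M\bigl(\sigma_t^N-\Phi_\varepsilon(\rho_t^\varepsilon)\bigr)\,\dd(\pi_t^N-\rho_t^\varepsilon).
\]

\textbf{Step 2.} Expand $I_t$ into four terms. We bound $\int\cK_M\sigma_t^N\,\dd\pi^N_t$ from below by Lemma \ref{lm:prod}. In the other three terms $\cK_M$ acts on one of the smooth functions $\rho^\varepsilon$ and $\Phi_\varepsilon(\rho^\varepsilon)$, so it may be removed with an error that vanishes as $M\to\infty$. Replacing $\Phi_\varepsilon$ by $\Phi$ then costs at most $2m\varepsilon+o(1)$. Therefore
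\[
\liminf_{M\to\infty}\liminf_{N\to\infty}\E\int_0^tI_{t'}\,\dd t'\ge\liminf_{N\to\infty}\int_{\{t'\le t\}}w\,\dd\Theta_N-2mt\varepsilon ,
\]
where, with $a=\rho^\varepsilon(t',z)$,
\[
w(t',z,\omega)=\omega_0\bigl(g(\omega_0)-\Phi(a)\bigr)-(1+a)g(\omega_0)+a\Phi(a).
\]

\textbf{Step 3.} The function $w$ is not uniformly integrable in general, but the condensate contributes with the right sign. Indeed $g(k)\to1$ and $\Phi\le1$, so for every $\alpha>0$ the continuous function $w+\alpha\omega_0$ is bounded below. Apply Fatou's lemma to it, use $\int\omega_0\,\dd\Theta_N\le C$, and let $\alpha\to0$. This gives
\[
\liminf_{N\to\infty}\int_{\{t'\le t\}}w\,\dd\Theta_N\ge\int_0^t\!\!\int_{\T^d}\!\int\nu_\varphi(w)\,Y_{t',z}(\dd\varphi)\,\dd z\,\dd t' .
\]
By \eqref{eq:ibp}, $\nu_\varphi[(\omega_0-1)g(\omega_0)]=\varphi R(\varphi)$. Since $\varphi=\Phi(R(\varphi))$, inequality \eqref{eq:mono} gives
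\[
\nu_\varphi(w)=\bigl(R(\varphi)-a\bigr)\bigl(\varphi-\Phi(a)\bigr)\ge\bigl(\varphi-\Phi(a)\bigr)^2/g^* .
\]

\textbf{Step 4.} Insert these bounds in \eqref{eq:energy} and let $M\to\infty$. By monotonicity of $\|\cdot\|_{(M)}$, for every fixed $M_0$,
\[
\limsup_{N\to\infty}\E\|\pi_t^N-\rho_t^\varepsilon\|_{(M_0)}^2+\frac2{g^*}\int_0^t\!\!\int\!\!\int\bigl(\varphi-\Phi(\rho^\varepsilon)\bigr)^2Y_{t',z}(\dd\varphi)\,\dd z\,\dd t'\le\|\rho_0-\rho_0^\varepsilon\|_{-1}^2+4mt\varepsilon .
\]
The right hand side tends to $0$ with $\varepsilon$. Hence every Fourier coefficient of $\pi_t^N$ converges in probability to that of $\rho_t$, and $Y_{t,z}=\delta_{\sigma(t,z)}$ almost everywhere. These limits do not depend on the subsequence. By Lemma \ref{lm:lin}, $t\mapsto\hat\pi^N_t(k)$ is uniformly close to a function with bounded Lipschitz constant. So the convergence is uniform in $t\le T$, and (i) follows.

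\textbf{Step 5.} We now know that $\Theta_N\to\dd t\,\dd z\,\nu_{\sigma(t,z)}$. In (ii) we may replace $\psi$ by the average $\psi^\ell$ of its translates over a box of side $\ell$, with an error that vanishes as $N\to\infty$. For continuous $\Psi(t,z)$, the law of large numbers gives
\[
\lim_{\ell\to\infty}\lim_{N\to\infty}\int|\psi^\ell-\Psi|\,\dd\Theta_N=\int_0^T\!\!\int_{\T^d}|\nu_\sigma(\psi)-\Psi|\,\dd z\,\dd t .
\]
Letting $\Psi$ approach $\nu_\sigma(\psi)$ in $L^1$ proves (ii).
\end{proof}

\subsection{Proof of Proposition \ref{pr:sharp}}

\begin{proof}[Proof of Proposition \ref{pr:sharp}]
For continuous $H$ the variance of $\int H\,\dd\pi_0^N$ is $O(N^{2-d})$, so $\pi_0^N\to\rho_0$. The expected number of initially occupied vertices is $O(N^{d-2})$. Each of them emits particles at a bounded rate. So the expected number of occupied vertices at time $tN^2$ is at most $C(t+N^{-2})N^d$. For smooth $H$ it follows that
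\[
\Bigl|\E\int H\,\dd(\pi_t^N-\pi_0^N)\Bigr|=\Bigl|\int_0^tN^{-d}\,\E\bigl\la N^2A[H(\cdot/N)],u(t'N^2)\bigr\ra\dd t'\Bigr|\le C_Ht^2+o(1).
\]
On the other hand $\int H\,\dd(\rho_t-\rho_0)=t\int\Phi(\rho_0)\,\cA H+o(t)$ as $t\to0$. The coefficient of $t$ is nonzero for a suitable $H$, because $\Phi(\rho_0)$ is not constant. The total mass is bounded in $L^2$, so convergence in probability would imply convergence of expectations. For small $t$ this is impossible.
\end{proof}

\section{One block estimate}\label{sc:5}

\begin{proof}[Proof of Lemma \ref{lm:one}]
\textbf{Step 1.} Since $\log g(k)!\le Ck$, the relative entropy of the initial law is $-\log\nu(\omega(0))\le CN^d$. Use the inequality $a\log(b/a)\le b-a-(\sqrt b-\sqrt a)^2$, the stationarity of $\nu$ and \eqref{eq:ibp}. They give
\[
\frac{\dd}{\dd s}\nu\bigl[f_s^N\log f_s^N\bigr]\le-\frac12\sum_{x,y}p_N(x,y)\cD_{xy}(s).
\]
By (E1), $\la f,-Af\ra=\frac12\sum_{x,y}p_N(x,y)(f(y)-f(x))^2$. Apply the first inequality of (E2) to the function $x\mapsto\sqrt{f_s^N(\omega+\delta_x)}$ and integrate over $\omega$. We obtain
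\[
\sum_{|x-y|=1}\cD_{xy}\le C\sum_{x,y}p_N(x,y)\cD_{xy}.
\]
As relative entropy is nonnegative, (i) follows.

\textbf{Step 2.} We have $\int\omega_x\,\dd\Theta_N\le C$ for every $x$, so the sequence is tight. A limit point has the form $\dd t\,\dd z\,\mu_{t,z}$, and $\mu_{t,z}(\omega_0)<\infty$ almost everywhere by Fatou's lemma.

Let $\chi(t,z)$ be continuous, let $F$ be bounded and local, and let $x,y$ be neighbours. By \eqref{eq:cs} and (i),
\[
\int\chi\,\bigl(u_xF(\omega-\delta_x)-u_yF(\omega-\delta_y)\bigr)\dd\Theta_N=O(1/N).
\]
So for almost every $(t,z)$ the measure $\mu=\mu_{t,z}$ satisfies
\begin{equation}\label{eq:rev}
\mu\bigl[g(\omega_x)F(\omega-\delta_x)\bigr]=\mu\bigl[g(\omega_y)F(\omega-\delta_y)\bigr].
\end{equation}
This extends to all $x,y\in\Z^d$ by following a path, and to all bounded measurable $F$ by a monotone class argument.

\textbf{Step 3.} Let $\Lambda$ be a finite box. By \eqref{eq:rev}, $\mu(\omega_\Lambda)\prod_{x\in\Lambda}g(\omega_x)!$ depends only on $\sum_{x\in\Lambda}\omega_x$. Thus $\mu$ is exchangeable. By de Finetti's theorem it is a mixture of product measures, whose common marginal $q$ is a tail measurable function of $\omega$.

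In \eqref{eq:rev} take $F$ to be $\ind\{\omega_x=k,\omega_y=j\}$ times a bounded function of $q$. This shows that almost surely
\[
g(k+1)q(k+1)q(j)=q(k)\,g(j+1)q(j+1)\qquad\text{for all }j,k\ge0 .
\]
Summing over $j$ gives $g(k+1)q(k+1)=\varphi\,q(k)$, with $\varphi=\sum_jg(j)q(j)$. So $q$ is the marginal of $\nu_\varphi$. In particular $Z(\varphi)<\infty$, which forces $\varphi\le1$. Finally $R(\varphi)<\infty$ almost surely, because $\mu(\omega_0)<\infty$.
\end{proof}

\section{Homogenisation of cycle environments}\label{sc:6}

\begin{proof}[Proof of Lemma \ref{lm:env}]
Condition (E1) is immediate. The increments of $h$ around a closed path sum to zero, so
\[
\mathcal E(f,h):=\la f,-Ah\ra=\sum_{x,c}w_c(x)\sum_{(y,z)\in x+c}\bigl(f(y)-f(x)\bigr)\bigl(h(y)-h(z)\bigr).
\]
This gives the sector condition. Ellipticity follows from $\mathcal E(f,f)=\frac12\sum p_N(y,z)(f(y)-f(z))^2$ and the connectivity assumption.

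For (E3) we use Tartar's method of oscillating test functions; see \cite{jko}. The Lax--Milgram lemma, applied to stationary gradient fields, gives functions $\phi_1,\dots,\phi_d$ on $\Z^d$ that are harmonic for the reversed walk. The increments of $\phi_i$ are stationary and square integrable, with the same mean as those of the coordinate $x_i$. By the ergodic theorem, after constants are subtracted, $\phi_i(\lfloor Nz\rfloor)/N\to z_i$ in $L^2_{\rm loc}$ almost surely. Let $\bar a$ be the matrix whose $i$th row is the mean of
\[
\sum_cw_c(0)\sum_{(y,z)\in c}\bigl(\phi_i(y)-\phi_i(0)\bigr)(y-z).
\]
For $v\in\mathbb R^d$, harmonicity shows that $v\cdot\bar av$ is the mean energy per vertex of $\sum_iv_i\phi_i$. So the symmetric part $D$ of $\bar a$ is positive definite.

Let $v_N=(1-N^2A)^{-1}[F(\cdot/N)]$. By (E2), $\|\nabla v_N\|^2\le CN^{d-2}$. Along a subsequence the rescaled $v_N$ converge in $L^2(\T^d)$ to some $v\in H^1$, and the fluxes
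\[
\xi_N(x)=N\sum_cw_c(x)\sum_{(y,z)\in x+c}(y-x)\bigl(v_N(y)-v_N(z)\bigr)
\]
converge weakly in $L^2$ to some $\xi$. Testing against smooth functions gives $v-\nabla\cdot\xi=F$ on $\T^d$.

Let $H$ be smooth with compact support in $(0,1)^d$, and write $H_N=H(\cdot/N)$. For large $N$ we have $\mathcal E(\phi_i,H_Nv_N)=0$ by harmonicity. Subtract this from $\mathcal E(H_N\phi_i,v_N)$. The terms that contain increments of both $\phi_i$ and $v_N$ cancel to leading order. Multiplying by $N^{1-d}$ and using the ergodic theorem, we obtain
\[
\int Hz_i\,(F-v)=\int z_i\,\nabla H\cdot\xi-\int v\,(\bar a\nabla H)_i .
\]
The left hand side also equals $\int\nabla(Hz_i)\cdot\xi$. Hence $\xi=\bar a\nabla v$ almost everywhere, and $v=(1-\cA)^{-1}F$. The limit does not depend on the subsequence, which proves (E3).
\end{proof}

\end{document}
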